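\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\diam{\operatorname{diam}}
\def\len{\operatorname{len}}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\F{\mathcal F}

\begin{document}

\title{Metrics on the Sierpinski carpet and the cube by random weight functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the weight function of a multiplicative cascade on the Sierpinski carpet, or on the cube of any dimension $d\geq2$. For exactly one power of the weight function, the distances given by chains of $n$-cells converge in probability, with no normalization, to a metric. The limit is geodesic and self-similar. The result covers every non-degenerate lognormal cascade, and settles for these cascades the problem of constructing a cascade metric in more than one dimension, which goes back to Benjamini and Schramm.
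\end{abstract}
\maketitle

\section{Introduction}\label{intro}

The Brownian motion of Barlow and Bass \cite{BB} on the Sierpinski carpet can be time changed by a singular measure \cite{BK}. The Euclidean metric then no longer describes the heat kernel, and one has to build a metric out of the measure. Kigami \cite{Kig09} did this by giving each cell a weight and minimizing the total weight of a chain of cells. The difficult case is the critical power of the weight, since only there can the metric satisfy the chain condition. Gu, Qiu and Ruan \cite{GQR} solved this problem for the symmetric self-similar weights on the carpet, which have a ratio $r_1$ at the corner cells and a ratio $r_2$ at the other cells. One obtains a metric exactly when $\min\{2r_1+r_2,r_1+2r_2\}\geq1$, and the chain condition holds exactly in the case of equality.

Their proof uses two facts: neighboring cells have comparable weights, and chains can be reflected onto straight lines. Both fail for random self-similar measures, which are not volume doubling. Time changes by such measures were studied in \cite{Kig19}, where a protodistance takes the place of the missing metric.

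The same question is well known in probability. Benjamini and Schramm \cite{BS} studied the metric of a multiplicative cascade on an interval as a model of quantum gravity, and the construction on the square was left open; see also \cite{Be}. Khristoforov, Kleptsyn and Triestino \cite{KKT} solved the analogous problem on hierarchical graphs, where a cell meets the rest of the space in two points. On the square, Ding and Goswami \cite{DGo} estimated the growth exponent of the distances for lognormal weights. When the cascade is replaced by the planar Gaussian free field, the metric was constructed by Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF} and Gwynne and Miller \cite{GM}. Tightness for stationary log-correlated Gaussian fields in higher dimensions is due to Ding, Gwynne and Zhuang \cite{DGZ}. These results do not apply to cascades. A cascade is not translation invariant, and the ratio of the weights on the two sides of a grid line is unbounded at small scales. So it may cost far more to go around an annulus than to cross it.

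In this paper we construct the cascade metric. Let $K=\bigcup_{i=1}^NF_i(K)$ be one of the following sets, where each $F_i$ is a homothety of ratio $1/b$:
\begin{itemize}
\item the cube $[0,1]^d$, with $d\geq2$, $b\geq2$ and $N=b^d$;
\item the standard Sierpinski carpet, with $d=2$, $b=3$ and $N=8$.
\end{itemize}
Let $\Sigma^n=\{1,\ldots,N\}^n$. For $w\in\Sigma^n$, we write $F_w=F_{w_1}\circ\cdots\circ F_{w_n}$, and identify $w$ with the \textit{$n$-cell} $K_w=F_w(K)$. A \textit{chain} is a finite sequence of cells in which consecutive cells intersect. It is a chain between $x$ and $y$ if its first cell contains $x$ and its last cell contains $y$.

Let $W_w$, for nonempty words $w$, be independent positive random variables. We assume that $W_{wi}$ has the law of $W_i$, and that $W_i$ and $W_j$ have the same law whenever a symmetry of $[0,1]^d$ maps $K_i$ to $K_j$. We also assume:
\begin{enumerate}
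\item[(W1)] $\E W_i^t<\infty$ for all $t\in\mathbb R$;
\item[(W2)] $\sum_i\E W_i^{p_0}<1$ for some $p_0>0$;
\item[(W3)] each $W_i$ has a positive continuous density on $(0,\infty)$.
\end{enumerate}
The \textit{random weight function} is $g(w)=W_{w_1}W_{w_1w_2}\cdots W_{w_1\cdots w_n}$. Condition (W2) makes $\max_{w\in\Sigma^n}g(w)$ tend to $0$, as is required of a weight function in \cite{Kig09,GQR}. For $t>0$, define
\[
D_{n,t}(x,y)=\min\Big\{\sum_ig(w(i))^t:\ (w(i))_i\text{ is a chain of $n$-cells between $x$ and $y$}\Big\}.
\]
If $Y$ is a function of the weights, we denote by $Y^w$ the same function of the weights $(W_{wv})_{v\neq\emptyset}$ below $w$. Our main result is the following.

\begin{theorem}\label{th1.1}
Assume {\rm(W1)--(W3)}. There is a unique $s>0$ such that $D_{n,s}$ converges in probability, uniformly on $K\times K$, to a metric $D$. Almost surely, $D$ is geodesic, induces the Euclidean topology, and satisfies
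\begin{equation}\label{glue}
D(x,y)=\inf\sum_{j=1}^kW_{i_j}^s\,D^{i_j}\big(F_{i_j}^{-1}x_{j-1},F_{i_j}^{-1}x_j\big),
\end{equation}
where the infimum is over all finite sequences $x=x_0,\ldots,x_k=y$ and $i_1,\ldots,i_k$ with $x_{j-1},x_j\in K_{i_j}$.
\end{theorem}

The disorder is not assumed to be small. For example, let $W_i=N^{-1}e^{\gamma G_i-\gamma^2/2}$ with $G_i$ standard normal. The theorem applies whenever $0<\gamma^2<2\log N$, which is the whole range in which the cascade measure is non-degenerate \cite{KP}.

On the carpet, the theorem gives a metric which matches a cascade measure as the metrics of \cite{GQR} match a self-similar measure. Let $\rho>1$ be the resistance scaling factor of the carpet.

\begin{corollary}\label{cor1.2}
Let $\mu$ be the cascade measure on the Sierpinski carpet whose weights satisfy {\rm(W1)}, {\rm(W3)}, $\sum_i\E W_i=1$ and $\sum_i\E[W_i\log W_i]<0$. There are a constant $\beta>0$ and a random metric $D$ with the chain condition such that the random variables
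\[
\log\frac{\diam_D(K_w)^\beta}{\rho^{-|w|}\mu(K_w)},\qquad w\in\bigcup_n\Sigma^n,
\]
form a tight family.
\end{corollary}

We do not prove heat kernel estimates here. Also, (W3) excludes deterministic weights, so Theorem \ref{th1.1} does not contain the result of \cite{GQR}.

The proof has three parts. First, the normalized distances are compact for convergence in probability along suitable sequences. Here we use the Efron--Stein inequality, as in \cite{DDDF,DGZ}. The zero set of a limit is then deterministic, and it can be reflected although the weights cannot. This gives a random version of the dichotomy in \cite[Lemma 2.3]{GQR}. Second, we follow an optimal chain by a coarser chain, and control the irregular places by resampling, in the spirit of \cite{vdBK}. This step deals with the unbounded ratios, and shows that all limits are bi-Lipschitz equivalent. Third, we show that an optimal Lipschitz constant could be improved unless the limits are proportional. The idea of doing so by forcing a geodesic through shortcuts is due to Gwynne and Miller \cite{GM}, and a counting version of it appears in \cite{DGw}.

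The three parts occupy Sections \ref{sec2}, \ref{sec3} and \ref{sec4}. In Section \ref{sec5} we remove the normalization and prove Theorem \ref{th1.1} and Corollary \ref{cor1.2}.

\section{Compactness and non-degeneracy}\label{sec2}

Euclidean distances are measured in the maximum norm, and $B(z,r)$ is the closed ball of this norm. We put $K^\circ=K\cap(0,1)^d$ and $\partial K=K\setminus K^\circ$, and call $F_w(\partial K)$ the boundary of $K_w$. Let $V$ be the set of vertices of $[0,1]^d$, and let $\F_n$ be the $\sigma$-field generated by the $W_w$ with $|w|\leq n$.

\subsection{The critical exponent}
For $0<t\leq p_0$, let
\[
L_t(n)=\max_{x,y\in V}\|D_{n,t}(x,y)\|_{p_0/t}.
\]

\begin{lemma}\label{lem-exp}
We have $L_t(n+m)\leq L_t(n)L_t(m)$. There is $s\in(0,p_0)$ such that $L_s(n)^{1/n}\to1$.
\end{lemma}

\begin{proof}
Two intersecting $n$-cells have a common vertex. Take an optimal chain of $n$-cells, and cross each of its cells from vertex to vertex by $(n+m)$-cells. Minkowski's inequality, conditionally on $\F_n$, gives the first assertion.

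Hence $\psi(t)=\lim_n\frac{p_0}{nt}\log L_t(n)$ exists. An optimal chain has at most $N^n$ cells, so comparing $\ell^t$ and $\ell^{t'}$ norms gives
\[
D_{n,t'}^{1/t'}\leq D_{n,t}^{1/t}\leq N^{n(1/t-1/t')}D_{n,t'}^{1/t'},\qquad t<t'.
\]
A chain between distinct vertices has at least $b^n$ cells, and $\E\min_{\Sigma^n}g^{p_0}\geq(\sum_i\E W_i^{-p_0})^{-n}$ by Jensen's inequality. Thus $\psi$ is finite and continuous, and $\psi(t)\to\infty$ as $t\to0$. Finally, $\psi(p_0)\leq\log\sum_i\E W_i^{p_0}<0$.
\end{proof}

From now on we replace $W_w$ by $W_w^s$. We write $D_n=D_{n,s}$, $L=L_s$ and $p=p_0/s>1$. The \textit{weight} of a chain is the sum of $g$ over its cells. By Fekete's lemma,
\begin{equation}\label{basic}
\theta:=\Big(\sum_i\E W_i^p\Big)^{1/p}<1,\qquad L(n)\geq1,\qquad L(n)^{1/n}\to1.
\end{equation}

Let $Z_n$ be the least number such that any two $n$-cells are the ends of a chain of $n$-cells of weight at most $Z_n$. As in the proof above,
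\begin{equation}\label{jensen}
\E[D_{n+m}(x,y)\mid\F_n]\leq\E Z_m\cdot D_n(x,y),\qquad x,y\in K.
\end{equation}
Put $\Omega_{n,k}=\max_{|w|=k}g(w)Z_{n-k}^w$. One can go from a vertex of a cell to a vertex of its parent by crossing at most $N$ children of the parent from vertex to vertex. Moreover, $\|\max_{|w|=i}g(w)Y^w\|_p\leq\theta^i\|Y\|_p$ for every $Y\geq0$. Summing over the levels, we get
\begin{equation}\label{modulus}
\|\Omega_{n,k}\|_p\leq C\sum_{i=k}^n\theta^iL(n-i).
\end{equation}

Fix $\varepsilon>0$ with $\theta e^\varepsilon<1$. For $A\geq1$, let
\[
\mathcal R_A=\{n:\ L(n-k)\leq Ae^{\varepsilon k}L(n)\text{ for }0\leq k\leq n\}.
\]
This set is infinite, since it contains the record times of $e^{\varepsilon n}L(n)$. For $n\in\mathcal R_A$, \eqref{modulus} gives
\begin{equation}\label{regular}
\|\Omega_{n,k}\|_p\leq C(\theta e^\varepsilon)^kL(n),\qquad\|Z_{n-k}\|_p\leq Ce^{\varepsilon k}L(n).
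\end{equation}

\subsection{Compactness}
Put an independent copy of the cascade on each translate $K+z$, $z\in\mathbb Z^d$. A \textit{region} $O$ is a connected finite union of cells of these translates, all of the same level. We define $D_n(\cdot,\cdot;O)$ by using only subcells of the cells of $O$.

\begin{lemma}\label{lem-compact}
The variables $(Z_n/L(n))^p$, $n\in\mathcal R_A$, are uniformly integrable. Every sequence tending to infinity in $\mathcal R_A$ has a subsequence along which, almost surely and for every region $O$, $D_n(\cdot,\cdot;O)/L(n)$ converges uniformly to a continuous pseudometric.
\end{lemma}

\begin{proof}
For the first assertion we adapt the moment argument of \cite{KP}. Write $Y_w=g(w)Z^w_{n-k}$ for $w\in\Sigma^k$. Then
\[
Z_n\leq\sum_wY_w\leq\Omega_{n,k}+N^k\max_{v\neq w}(Y_vY_w)^{1/2}.
\]
Divide by $L(n)$. By \eqref{regular}, the first term is uniformly small in $L^p$ when $k$ is large. For fixed $k$, the second term is bounded in $L^{2p}$, by independence. This proves uniform integrability.

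The bound \eqref{regular} also gives asymptotic equicontinuity in probability. So it suffices to show that, for fixed $x,y\in O$ and $T>0$, the variables $X_n=T\wedge(D_n(x,y;O)/L(n))$ are relatively compact in $L^2$.

Let $w$ be a cell of $O$ of a large level $j$, and let $\ell_w$ be the weight of the part of an optimal chain lying in $w$, divided by $L(n)$. By optimality, $\ell_w\leq g(w)Z^w_{n-j}/L(n)$. Replacing $W_w$ by an independent copy $W_w'$ increases $X_n$ by at most $\ell_wW_w'/W_w$. It does not increase $X_n$ at all unless $\sum_{|w|=j}\ell_w\leq T$. The Efron--Stein inequality therefore gives
\[
\E\operatorname{Var}(X_n\mid\F_k)\leq T\sum_{j>k}\E\Big[\max_{|w|=j}\ell_w\cdot\max_{|w|=j}(W_w'/W_w)^2\Big].
\]
By (W1), every moment of the last maximum grows subexponentially in $j$. By H\"older's inequality and \eqref{regular}, the right side tends to $0$ as $k\to\infty$, uniformly in $n$. For fixed $k$, the functions $\E[X_n\mid\F_k]$ are bounded and uniformly Lipschitz in finitely many variables $\log W_w$. The Arzel\`a--Ascoli theorem completes the proof.
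\end{proof}

\subsection{Non-degeneracy}

\begin{lemma}\label{lem-nondeg}
All limits in Lemma \ref{lem-compact} are almost surely metrics. Consequently, for $\kappa,q>0$ there is $\delta>0$ such that the following holds with probability at least $1-q$ for each large $n\in\mathcal R_A$: every chain of $n$-cells in $K+\{0,1\}^d$ of diameter at least $\kappa$ has weight at least $\delta L(n)$.
\end{lemma}

\begin{proof}
The second assertion follows from the first by compactness. Fix a convergent subsequence. A change of finitely many weights changes all distances by bounded factors. By Kolmogorov's zero-one law, applied to countably many pairs of closed balls, the zero set of the limit on $O$ is almost surely equal to a deterministic set $\mathcal N(O)$.

This set is a closed equivalence relation on $O$, and it increases with $O$. If an isometry maps the $k$-cells of $O$ onto those of $O'$, then it maps $\mathcal N(O)$ onto $\mathcal N(O')$. Indeed, the weights of level at most $k$ play no role, and the law of the others is invariant. By uniform integrability and the definition of $L(n)$, we have $\mathcal N(K)\neq K\times K$. We assume that $(x,y)\in\mathcal N(O)$ for some $x\neq y$, and derive a contradiction.

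\medskip
\textbf{Case 1.} $K$ is the cube. Let $k$ be large, and stop the optimal chains from $x$ to $y$ at distance $b^{-k}$ from $x$. In the limit we find $v$ with $|v|=b^{-k}$ and $(x,x+v)\in\mathcal N(O_k)$, for a region $O_k\subset B(x,3b^{-k})$.

Now apply $b$-adic translations and the symmetries of the cube, and use closedness. We get $(z,z+v')\in\mathcal N(K)$ for every signed permutation $v'$ of $v$, whenever $B(z,4b^{-k})\subset K$. The sum of two suitable vectors $v'$ is $2b^{-k}$ times any prescribed coordinate vector. Letting $k\to\infty$, we obtain $\mathcal N(K)=K\times K$.

\medskip
\textbf{Case 2.} $K$ is the carpet. Let $k$ be large. Consider three families of lines: those containing the sides, the midlines, and the diagonals of the squares of the $3^{-k}$-grid. They divide each square into eight triangles. Each triangle has one side in each family, and no point belongs to all three families.

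Join the centers of consecutive cells of an optimal chain from $x$ to $y$. The resulting path meets all three families. Take a minimal subpath which does so. One family is met only at its initial point, and another only at its final point. Between these points the subpath lies in a component of the complement of these two families. This component consists of two triangles with a common side, and the subpath meets that side. The two triangles lie in one square or in two adjacent squares.

Pass to the limit, and reflect in the common side if necessary. We obtain three points, one on each side of a single triangle, which are equivalent in the region formed by the square of that triangle and the square adjacent to it along the triangle. Mark the images of these points in all triangles, by successive reflections. Then adjacent triangles share the marked point on their common side.

Call a common side of two $k$-cells of $K$ an \textit{interface}. The marked points of the four triangles along an interface lie in one class of $\mathcal N(K)$. Two interfaces which are adjacent sides of one cell give the same class, since they share a marked point on a diagonal.

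As observed in \cite{GQR}, the segment from $(1/2,0)$ to $(1,1/2)$ is contained in $K$. It passes through each $k$-cell on its way from the midpoint of a side to the midpoint of an adjacent side. Hence all interfaces that it crosses give the same class. Letting $k\to\infty$, we see that its endpoints are equivalent. The same argument applies to its symmetric images in every cell. So the midpoints of the four sides of any cell are equivalent in $\mathcal N(K)$. The cells of each level are connected through interfaces, and therefore $\mathcal N(K)=K\times K$.
\end{proof}

\section{Chains along an optimal chain}\label{sec3}

Fix $x\neq y$ in $K$, and let $\Gamma=(u_t)_t$ be an optimal chain for $D_{n+m}(x,y)$, with ties broken by a fixed rule. We say that $\Gamma$ \textit{visits} $w$ at time $t$ if $u_t$ is a subcell of $w$. An $n$-cell $w$ is \textit{$\delta$-pivotal} if $x,y\notin K_w$ and the part of $\Gamma$ strictly between its first and last visits to $w$ has weight at least $\delta L(m)g(w)$.

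Given an event $\mathcal B$ defined by the weights, we call an $n$-cell $w$ \textit{bad} if $\mathcal B^w$ occurs. We call $m$ \textit{$(A,\alpha)$-admissible} if $\#(\mathcal R_A\cap[m,m+j))\geq\alpha j$ for all $j\geq1$.

\begin{proposition}\label{prop-shadow}
For $A\geq1$ and $\alpha,\eta>0$ there are $q_0,\delta\in(0,1)$ and $m_0$ with the following property. Let $m\geq m_0$ be $(A,\alpha)$-admissible, $x\neq y$, and $\P(\mathcal B)\leq q_0$. For each $n$ there are a random set $\Pi$ of $\delta$-pivotal $n$-cells, none of them bad, and a random variable $R\geq0$, such that:
\begin{enumerate}
\item[1.] $\displaystyle D_n(x,y)\leq\sum_{w\in\Pi}g(w)+\frac R{L(m)}$ and $\displaystyle\sum_{w\in\Pi}g(w)\leq\frac{2D_{n+m}(x,y)}{\delta L(m)}$;
\item[2.] apart from cells of total weight at most $R$, each $u_t$ lies in an $n$-cell which is not bad, and $t$ lies between visits to two cells of $\Pi$ (possibly equal) which intersect this $n$-cell and each other;
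\item[3.] for each fixed $l$, $\E[R\mid\F_l]\leq\eta\,\E[D_{n+m}(x,y)\mid\F_l]+o(1)$.
\end{enumerate}
Here $o(1)$ tends to $0$ in $L^1$ as $n\to\infty$. If $L$ is bounded, it does so uniformly in $m$ and $\mathcal B$.
\end{proposition}

\begin{proof}
By admissibility we can choose \textit{depths} $0=j_0<j_1<\cdots$ such that
\[
m+j_i\in\mathcal R_A,\qquad j_{i+1}-j_i\geq5,\qquad j_i\leq C_1i,
\]
where $C_1$ depends only on $\alpha$. Define $\tau>0$ by $1/p+2\tau=1$, and put $\Lambda=1+\sum_i\|W_i\|_{1/\tau}$. For $|w|\leq n$, let $U_w$ be the sum of $g(v)/g(w)$ over all $n$-cells $v$ in $w$. Then $\|U_w\|_{1/\tau}\leq\Lambda^{n-|w|}$. Fix $q>0$ so small that
\begin{equation}\label{qchoice}
(e^\varepsilon\Lambda N)^{C_1}q^\tau\leq\tfrac12,\qquad Nq^{1/(2C_1)}\leq\tfrac12.
\end{equation}

\medskip
\textbf{Step 1. Good sites.} Let $j$ be a depth, $k=n-j\geq n/2$, and $\lambda=L(m+j)$. A \textit{site} of depth $j$ is a $(k+4)$-cell $c$. Let $z_c$ be its center, and let $S(c)$ be the set of $k$-cells meeting $B(z_c,b^{-k}/3)$. There are at most $2^d$ such cells, and they have a common vertex. The \textit{core} of $c$ consists of the $(k+4)$-cells which intersect $c$.

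For $j>0$, we call $c$ \textit{good} if the following conditions hold.
\begin{enumerate}
\item[(a)] Every chain of $(n+m)$-cells in $S(c)$ which does not visit the core and has diameter at least $\kappa b^{-k}$ satisfies $\sum_ug(u)/g(u|_k)\geq\lambda/M$. Here $\kappa=2^{-d-6}$, and $u|_k$ is the $k$-cell containing $u$.
\item[(b)] $W_v\in[1/M,M]$ for all cells $v$ in $S(c)$ with $k\leq|v|\leq k+4$.
\item[(c)] $Z^v_{m+j-4}\leq M\lambda$ and $U_v\leq M\Lambda^j$ for all $(k+4)$-cells $v$ in $S(c)$ outside the core.
\end{enumerate}
By Lemma \ref{lem-nondeg} and \eqref{regular}, we may fix $M$ so that $c$ is good with probability at least $1-q$. We may also assume that, with probability at least $1/2$, the bound on $Z^v$ in (c) holds for all cells of the core.

A site of depth $0$ is called good if (a) holds with $1/\delta$ in place of $M$ and no cell of $S(c)$ is bad. We will choose $q_0$ at the end, and then $\delta$ so that this has probability at least $1-(2^d+1)q_0$. The constants $C$ below do not depend on $q_0$, $\delta$, $m$ or $n$.

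For $j>0$, goodness does not involve the weights strictly below the core cells. On the other hand, these weights determine the goodness of all sites of smaller depth inside $c$. In particular, the sites containing a fixed $(n+4)$-cell are good independently of each other.

\medskip
\textbf{Step 2. Marks.} Suppose that $c$ is good, that $x,y$ lie outside the cells of $S(c)$, and that a chain of $(n+m)$-cells between $x$ and $y$ visits the core at time $t$. Before it next leaves $B(z_c,b^{-k}/3)$, it contains $2^{d+1}+1$ disjoint sub-chains as in (a), provided $m_0$ is large. For each of them, choose a cell of least weight among the cells of $S(c)$ that it visits. Three of the sub-chains choose the same cell $w^+$. Let $t^+$ be a time at which the last of the three visits $w^+$.

The chain stays in $S(c)$ during $[t,t^+]$. Strictly between two visits to $w^+$ in $(t,t^+]$ lies the middle sub-chain, which avoids the core and has weight at least
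\begin{equation}\label{mark}
\lambda g(w^+)/M.
\end{equation}
Going backwards, we define $w^-$ and $t^-$ in the same way. We call $w^\pm$ the \textit{marked cells} of $t$. At depth $0$ the same holds with $M$ replaced by $1/\delta$, so the marked cells of $\Gamma$ are then $\delta$-pivotal.

Let $T_c$ be the weight of $\Gamma$ strictly between the earliest $t^-$ and the latest $t^+$, as $t$ ranges over all its visits to the core. We put $T_c=0$ if the assumptions of this step fail for $\Gamma$. For $j>0$, every marked cell $w$ satisfies $g(w)\leq MT_c/\lambda$.

\medskip
\textbf{Step 3. Resampling.} Let $j>0$, and put
\[
\widehat Z_c=1+\sum_vZ^v_{m+j-4}/\lambda,\qquad\widehat U_c=\Lambda^j+\sum_vU_v,
\]
where $v$ runs over the core. Let $\ell_c$ be the weight of the part of $\Gamma$ in $S(c)$. We claim that for $l<k$, and for every function $\varphi\geq0$ of the weights strictly below the core cells,
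\begin{equation}\label{resample}
\E[T_c\varphi\mid\F_l]\leq C\,\E[\widehat Z_c\varphi]\;\E[\ell_c\mid\F_l].
\end{equation}

Put $M_1=N^4M^5$ and $\zeta=1/(4MM_1)$. Form a new configuration by resampling all weights strictly below the core cells, and multiplying $W_w$ by $\zeta$ for each $w\in S(c)$. We mark its quantities with a star. Assume that $T_c>0$ and that the new core cells satisfy the bound on $Z^v$ in (c). The latter event is independent of the old configuration and has probability at least $1/2$.

Replace the part of $\Gamma$ between the extreme times $t^-$ and $t^+$ by a chain inside the two marked cells, which intersect. The rest of $\Gamma$ avoids the core. Hence
\begin{equation}\label{down}
D^*_{n+m}(x,y)\leq D_{n+m}(x,y)-T_c+\zeta M_1\lambda\big(g(w^-)+g(w^+)\big)\leq D_{n+m}(x,y)-T_c/2.
\end{equation}

Conversely, the cells of $\Gamma^*$ outside the core have old weight at most $D^*_{n+m}(x,y)+\ell_c^*/\zeta$ in total. If $\Gamma^*$ visits the core, apply Step 2 to it with the old weights. By \eqref{mark}, its marked cells satisfy $g(w)\leq M\ell_c^*/(\zeta\lambda)$. By (b) and (c), its part between the extreme times can be replaced by a chain of old weight at most $C\widehat Z_c\ell_c^*$. In either case,
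\[
D_{n+m}(x,y)\leq D^*_{n+m}(x,y)+C\widehat Z_c\ell_c^*.
\]
Together with \eqref{down}, this gives $T_c\leq C\widehat Z_c\ell_c^*$.

The variable $\widehat Z_c\varphi$ is independent of the new configuration. By (W3), the law of the new configuration, restricted to the event (b), has a bounded density with respect to the original law, also conditionally on $\F_l$. This proves \eqref{resample}.

\medskip
\textbf{Step 4. The coarse chain.} By \eqref{qchoice}, outside an event of probability at most $C2^{-n}$, every $(n+4)$-cell lies in a good site. On the exceptional event we put $\Pi=\emptyset$ and $R=D_{n+m}(x,y)+L(m)D_n(x,y)$. This contributes $o(1)$, by \eqref{basic}, \eqref{modulus} and H\"older's inequality.

Otherwise, let $r=3b^{-\lfloor n/2\rfloor}$, with $n$ large. Consider the times after the last visit of $\Gamma$ to $B(x,r)$ and before its next visit to $B(y,r)$. For each such $t$, take the good site of least depth containing $u_t$, and the corresponding open interval $(t^-,t^+)$. These intervals cover the real interval spanned by the times considered. Choose a minimal subcover and order it, so that
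\[
t_i^-<t_{i+1}^-<t_i^+<t_{i+1}^+.
\]
No time belongs to more than two of the chosen intervals.

The marked cells $w_1^-,w_1^+,w_2^-,w_2^+,\ldots$ form a chain. Indeed, $w_i^-$ and $w_i^+$ intersect. If $|w_i^+|\leq|w_{i+1}^-|$, consider the cell of level $|w_{i+1}^-|$ visited at time $t_i^+$. It is a subcell of $w_i^+$. It also belongs to the set $S(c)$ of the $(i+1)$-st interval, so it intersects $w_{i+1}^-$. The other case is symmetric.

Let $\Pi$ consist of the cells of this chain which come from depth $0$. The second inequality in assertion 1 follows from \eqref{mark}.

For a site $c$ of depth $j_i>0$, let $\mathcal H_c$ be the event that some $(n+4)$-cell in $c$ lies in no good site of smaller depth. The site can be used only if $\mathcal H_c$ occurs, and
\[
\P(\mathcal H_c)\leq CN^{j_i}q_0q^{i-1}.
\]
A marked cell $w$ of $c$ can be crossed by $n$-cells at cost $g(w)U_w\leq CT_c\widehat U_c/L(m+j_i)$. Also, $L(m)\leq Ae^{\varepsilon j_i}L(m+j_i)$. So assertions 1 and 2 hold with
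\[
R=C\sum_{i\geq1}e^{\varepsilon j_i}\sum_{c\text{ of depth }j_i}T_c\widehat U_c\mathbf 1_{\mathcal H_c}
+C\Omega_{n+m,\lfloor n/2\rfloor}+CL(m)\Omega_{n,\lfloor n/2\rfloor}.
\]
The last two terms account for the two ends, and they are $o(1)$ by \eqref{modulus}.

At each depth, $\sum_c\ell_c\leq CD_{n+m}(x,y)$. By \eqref{resample}, H\"older's inequality and \eqref{qchoice}, the conditional expectation of the first term is at most
\[
C\sum_{i\geq1}(e^\varepsilon\Lambda)^{j_i}\big(N^{j_i}q_0q^{i-1}\big)^\tau\,\E[D_{n+m}(x,y)\mid\F_l]
\leq Cq_0^\tau\,\E[D_{n+m}(x,y)\mid\F_l].
\]
We finish by choosing $q_0$ with $Cq_0^\tau\leq\eta$.
\end{proof}

Let $\mathcal L$ be the set of all subsequential limits of $D_n$, for uniform convergence in probability.

\begin{corollary}\label{cor-bounded}
The sequence $L(n)$ is bounded. The set $\mathcal L$ is nonempty and compact, and its elements are continuous metrics. There is a constant $C$ such that $D'\leq CD$ almost surely, for all $D,D'\in\mathcal L$.
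\end{corollary}

\begin{proof}
The sequence $e^{\varepsilon n}L(n)$ is at least $e^{\varepsilon n}$, and it grows by a factor at most $e^\varepsilon L(1)$ in one step. So $\mathcal R_1$ has lower density at least $2\alpha$, for some $\alpha>0$.

The $(1,\alpha)$-admissible integers also have positive lower density, by the usual argument for Pliss's lemma. Namely, $\#(\mathcal R_1\cap[0,n))-\alpha n$ grows linearly, with increments less than $1$. For each positive integer $h$, the time following its last value below $h$ is admissible, and these times are distinct.

Let $e(n)=\max_{x,y\in V}\E D_n(x,y)$. This sequence is submultiplicative. It is at most $L(n)$, and it is comparable to $L(n)$ on $\mathcal R_1$ by uniform integrability. Hence $e(n)\geq1$ and $e(n)^{1/n}\to1$. For every large admissible $m$, Proposition \ref{prop-shadow} with $\mathcal B=\emptyset$ gives
\[
e(n)\leq Ce(n+m)/L(m)+o(1),\qquad n\to\infty,
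\]
with $C$ independent of $m$. This forces $L(m)\leq C$, since otherwise $e$ would grow exponentially.

By Schnirelmann's theorem \cite[Chapter 7]{Na}, if a set of nonnegative integers has positive lower density and contains $0$ and $1$, then every positive integer is the sum of a bounded number of its elements. Since $L$ is submultiplicative, it is bounded.

Now take $A=\sup L$. Every integer lies in $\mathcal R_A$ and is $(A,1)$-admissible. So the second assertion follows from Lemmas \ref{lem-compact} and \ref{lem-nondeg}, and convergence to an element of $\mathcal L$ also holds in $L^p$. By \eqref{jensen} and Proposition \ref{prop-shadow},
\[
\E[D_{n+m'}(x,y)\mid\F_l]\leq C\,\E[D_n(x,y)\mid\F_l]\leq C'\,\E[D_{n+m}(x,y)\mid\F_l]+o(1).
\]
Let $n+m$ and $n+m'$ tend to infinity along the sequences defining $D$ and $D'$. Then let $n\to\infty$, and finally $l\to\infty$. Martingale convergence gives the last assertion.
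\end{proof}

\section{Uniqueness of the limit}\label{sec4}

The purpose of this section is to prove the following.

\begin{proposition}\label{prop-unique}
Any two elements of $\mathcal L$ are deterministic multiples of each other.
\end{proposition}

We first record some local properties of the limits. A \textit{multiplier} is a positive rational function $f$ on some $\Sigma^h$, which we also regard as a function on smaller cells. We write $D_n^f$ for the distance obtained by multiplying $W_w$ by $f(w)$ for $w\in\Sigma^h$. By (W3), if $D_{m_i}\to H$ in probability, then $D_{m_i}^f$ converges in probability to a metric $H^f$. After passing to a subsequence, we may also assume that $D_{m_i-h}\to H_h\in\mathcal L$ for each $h$.

\begin{lemma}\label{lem-local}
Almost surely, $H$ and all $H^f$ are geodesic, and the following hold for every path $\sigma$.
\begin{enumerate}
\item[1.] If $\sigma\subset K^\circ$ and $w\in\Sigma^h$, then $\len(F_w\sigma;H)=g(w)\len(\sigma;H_h^w)$.
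\item[2.] $(\min f)\len(\sigma;H)\leq\len(\sigma;H^f)\leq(\max f)\len(\sigma;H)$, where the extrema are over the cells meeting $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Optimal chains provide approximate midpoints, so the limits are geodesic by compactness. Since the limits are continuous metrics, optimal chains between points sufficiently close to a point $z$ eventually stay in any given neighborhood of $z$. Thus the stated relations hold for distances near each point of the path, and hence for lengths.
\end{proof}

A \textit{strip arc} is a simple arc $\sigma\subset K^\circ$ whose endpoints have distinct first coordinates $r_1<r_2$, neither of them a $b$-adic rational, and which lies in $[r_1,r_2]\times\mathbb R^{d-1}$. A geodesic between two sufficiently close points of $K^\circ$ with different first coordinates contains a strip arc.

\begin{lemma}\label{lem-wires}
Let $\sigma$ be a strip arc and let $a\neq a'$ be points of $\partial K$. There are disjoint continua $\chi,\chi'\subset K$, each meeting $\sigma$ exactly in one of its endpoints, with $\chi\cap\partial K=\{a\}$ and $\chi'\cap\partial K=\{a'\}$.
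\end{lemma}

\begin{proof}
For large $h$, the boundary $Q$ of the cube $[b^{-h},1-b^{-h}]^d$ lies in $K^\circ$ and surrounds $\sigma$. Join the left endpoint of $\sigma$ to $Q$ by going left, and the right endpoint by going right. Join $a$ and $a'$ to $Q$ from outside by short disjoint arcs. Stop all four arcs when they first meet $Q$.

In the cube, segments will do. In the carpet, use the nested cells containing the starting point. Each child has a horizontal side on one of the two horizontal trisecting segments of its parent, and these segments lie in $K^\circ$ apart from their ends. So one can pass from the left side of each cell to the left side of its parent, and similarly in the other directions.

We have obtained two pairs of distinct points on the topological sphere $Q$. In one of the two possible matchings, they can be joined by two disjoint, possibly trivial, arcs of $Q$.
\end{proof}

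In the next lemma, $\Gamma$ is again the optimal chain for $D_{n+m}(x,y)$.

\begin{lemma}\label{lem-force}
Let $H,H'\in\mathcal L$ and $c>0$. Assume that almost surely there are strip arcs $\sigma$ of arbitrarily small $H$-length with $\len(\sigma;H')<c\len(\sigma;H)$. For $q_0,\delta\in(0,1)$ there are $C,\xi>0$ such that the following holds whenever $m,m'$ are large and $D_m,D_{m'}$ are sufficiently close in probability to $H,H'$.

There is an event $\mathcal B$ with $\P(\mathcal B)\leq q_0$, outside which $Z_m\leq C$, such that for all $n$, $x\neq y$ and $w\in\Sigma^n$,
\begin{equation}\label{force}
\P(w\text{ is $\delta$-pivotal and not bad}\mid\F_n)\leq C\,\P(\mathcal J_w\mid\F_n).
\end{equation}
Here $\mathcal J_w$ is the event that $\Gamma$ has a sub-chain in $K_w$, at distance at least $\xi b^{-n}$ from the boundary of $K_w$, whose weight $\ell$ satisfies
\[
c\ell-D_{n+m'}(z,z')\geq\xi g(w)
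\]
for all $z$ in its first cell and $z'$ in its last cell.
\end{lemma}

\begin{proof}
A \textit{device} consists of disjoint unions $P,P'$ of cells of some level, and multipliers $f_0\geq1$ and $f$ of that level which agree outside $P\cup P'$. There are countably many devices. We say that a device \textit{works} for $a,a'\in\partial K$ if:
\begin{enumerate}
\item[(D1)] $P$ and $P'$ are neighborhoods in $K$ of $a$ and $a'$;
\item[(D2)] $H^f(z,z')<\delta/5$ and $H'^f(z,z')<cH^{f_0}(z,z')$ for all $z\in P$ and $z'\in P'$;
\item[(D3)] if $z\in P$ and $H^{f_0}(z,\partial K)\leq\diam_HK+2$, then $H(z,a)<\delta/5$, and the same holds for $P'$ and $a'$.
\end{enumerate}

\medskip
\textbf{Step 1. Construction.} We show that almost surely some device works for each pair $a\neq a'$. Take $\sigma$ as in the assumption, with $\ell=\len(\sigma;H)<\delta/5$. Take $\chi,\chi'$ from Lemma \ref{lem-wires}. Let $f_0$ equal $1$ on the $h_0$-cells meeting $\sigma$, and $h_0$ on all other cells.

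As $h_0\to\infty$, we have $H^{f_0}(\chi,\chi')\to\ell$. Indeed, $\sigma$ gives the upper bound. By Lemma \ref{lem-local}, minimizing paths have $H$-length at most $\ell$, and their uniform limits lie in $\sigma$. Such a limit joins the two endpoints of $\sigma$, so lower semicontinuity of length gives the lower bound. Likewise, the points $z$ with $H^{f_0}(z,\partial K)\leq\diam_HK+3$ approach $\partial K$ uniformly. Those in $\chi$ therefore approach $a$, and those in $\chi'$ approach $a'$.

Fix $h_0$ large, and then take $h$ much larger. Let $P,P'$ be the unions of the $h$-cells meeting $\chi,\chi'$. By continuity of $H^{f_0}$, conditions (D1) and (D3) hold, and $cH^{f_0}(P,P')>\len(\sigma;H')$.

Finally, let $f$ be a small constant on $P\cup P'$. As this constant tends to $0$, so do the diameters of the connected sets $P$ and $P'$, for both $H^f$ and $H'^f$. Since $f\leq1$ on all cells meeting $\sigma$, we obtain (D2).

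\medskip
\textbf{Step 2. The bad event.} The conditions are open in $(a,a')$. So finitely many devices suffice for the compact set of pairs with $H(a,a')\geq\delta/2$. Consequently there are a deterministic finite family of devices and $\xi,M>0$ such that, with probability at least $1-q_0/2$:
\begin{itemize}
\item some device of the family works for each such pair, with neighborhoods of radius $\xi$ in (D1) and a margin $3\xi$ in the strict inequalities;
\item for each device of the family, all points within Euclidean distance $\xi$ of $\partial K$ are within $H^{f_0}$-distance $1/2$ of it;
\item $\diam_HK\leq M$, and all weights that the devices modify lie in $[1/M,M]$.
\end{itemize}
Let $\mathcal B$ be the event that one of these properties fails, or that one of the following quantities exceeds a sufficiently small constant $\xi_1$, depending on $c,\delta,\xi$:
\begin{itemize}
\item the uniform distance of $D_m$, $D_m^{f_0}$, $D_m^f$ or $D_{m'}^f$ from the corresponding limit;
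\item the weight, modified or not, of a single $m$-cell.
\end{itemize}
Under the hypotheses of the lemma, $\P(\mathcal B)\leq q_0$.

\medskip
\textbf{Step 3. Forcing.} Let $w$ be $\delta$-pivotal and not bad. We identify $K_w$ with $K$, and measure all weights in units of $g(w)$. We omit the errors caused by the approximation and by end cells of sub-chains. They are bounded by a fixed multiple of $\xi_1$, and every inequality below has room for them.

Choose $a,a'\in\partial K$ in the first and last cells of $\Gamma$ inside $w$. By optimality, $D_{n+m}(a,a')\geq\delta$. So some device works for $a,a'$. Apply its multiplier $f$ inside $w$, and let $\Gamma^f$ be the new optimal chain. By (D2),
\begin{equation}\label{saving}
D_{n+m}^f(x,y)\leq D_{n+m}(x,y)-4\delta/5.
\end{equation}
No weight outside $P\cup P'$ has decreased. Hence $\Gamma^f$ visits $P\cup P'$.

Consider the part of $\Gamma^f$ from its last entry into $w$ before the first such visit to its first exit from $w$ after the last one. Its modified weight is at most $Z_m^w$. Otherwise, replacing it by an optimal chain inside $w$ for the original weights would contradict \eqref{saving}. Hence (D3) applies at the first and last visits to $P\cup P'$.

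If both of these visits were in $P$, they could be joined through $a$ at an original cost of at most $2\delta/5$. This again contradicts \eqref{saving}. The same holds for $P'$. So $\Gamma^f$ visits both sets, and it has a sub-chain joining points $z\in P$ and $z'\in P'$ which otherwise visits neither. By optimality and (D2), its weight $\ell$ is at most $\delta/5$.

If this sub-chain came within distance $\xi$ of $\partial K$, then (D3) would apply to both $z$ and $z'$. We would get $D_{n+m}(a,a')\leq3\delta/5$, which is false. So the sub-chain stays inside $w$ and away from its boundary, and $\ell\geq H^{f_0}(z,z')$. By the margin in (D2), the modified configuration belongs to $\mathcal J_w$.

There are finitely many devices. By (W3), each of them changes the law by a bounded density on the complement of $\mathcal B^w$. This proves \eqref{force}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-unique}]
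Let $D_{k_j}\to D$ and $D_{k_j'}\to D'$. By Corollary \ref{cor-bounded}, there are optimal deterministic constants $0<c_-\leq c_+<\infty$ such that $c_-D\leq D'\leq c_+D$ almost surely. Suppose that $c_-<c_0<c_+$ for some $c_0$.

After passing to a subsequence, $(D_{k_j-n},D_{k_j'-n})$ converges as $j\to\infty$, for each $n$. By compactness of $\mathcal L$, these limits converge to a pair $(H,H')$ along some sequence $n=n_i\to\infty$.

For each $h$, consider the strip arcs which are $H_h$-geodesics. With probability at least $1/2$ one of them satisfies $\len(\sigma;H_h')\leq c_0\len(\sigma;H_h)$, or else the same is true with the inequality reversed. One of these alternatives holds for infinitely many $h$.

Suppose that it is the first. The weights below the $N^h$ cells of level $h$ are independent, and $\max_{|w|=h}g(w)\diam_{H_h^w}K\to0$ almost surely by \eqref{modulus}. By Lemma \ref{lem-local} and the Borel--Cantelli lemma, the assumption of Lemma \ref{lem-force} holds with $c=c_+$. Under the second alternative it holds for $(H',H)$ with $c=1/c_-$, and we exchange $D$ and $D'$. So we may assume the first.

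By \eqref{jensen}, there is $\eta>0$ with $2\eta\,\E[D_{n+m}(x,y)\mid\F_n]\leq D_n(x,y)$ for all $n,m,x,y$. Take $q_0,\delta$ from Proposition \ref{prop-shadow} for this $\eta$. For $n=n_i$ with $i$ large, and then $j$ large, Lemma \ref{lem-force} applies with $m=k_j-n$ and $m'=k_j'-n$. Combining the two results, we get
\begin{equation}\label{manygains}
\eta\,\E[D_{k_j}(x,y)\mid\F_l]\leq C\,\E\Big[\sum_{w\in\Sigma^n}g(w)\mathbf 1_{\mathcal J_w}\Bigm|\F_l\Big]+o(1).
\end{equation}

The sub-chains in the events $\mathcal J_w$ are disjoint, and their complement in $\Gamma$ has at most $N^n+1$ pieces. The triangle inequality for $D_{k_j'}$ gives
\[
\xi\sum_wg(w)\mathbf 1_{\mathcal J_w}\leq c_+D_{k_j}(x,y)-D_{k_j'}(x,y)+(N^n+1)\sup\big(D_{k_j'}-c_+D_{k_j}\big)_+.
\]
Insert this in \eqref{manygains}. Let $j\to\infty$, then $i\to\infty$, and finally $l\to\infty$. We obtain
\[
D'(x,y)\leq(c_+-\eta\xi/C)D(x,y)\quad\text{almost surely}.
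\]
The constants do not depend on $x,y$. By continuity, this contradicts the optimality of $c_+$.
\end{proof}

\section{Convergence and application to cascade measures}\label{sec5}

By Proposition \ref{prop-unique} and uniform integrability, $D_n/L(n)$ converges uniformly in $L^p$ to a geodesic metric $D_*$. It remains to prove that $L(n)$ converges and that \eqref{glue} holds.

We note first that $L(n-1)/L(n)\to1$. Indeed, by Lemma \ref{lem-local}, any subsequential limit $r$ of this ratio satisfies $\len(F_1\sigma;D_*)=rW_1\len(\sigma;D_*^1)$ for all paths $\sigma\subset K^\circ$. So the ratio converges, and its limit is $1$ because $L$ is bounded above and below.

Put $L^*=\limsup L(n)$, and fix an infinite set $\mathcal M$ along which $L(m)\to L^*$. Let $G_n$ be the union of the boundaries of the $n$-cells. The next lemma says that an optimal chain spends little of its weight near $G_n$.

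\begin{lemma}\label{lem-layer}
For $\eta>0$ there is $r>0$ such that the following holds for all large $m\in\mathcal M$ and all $x\neq y$. The expected total weight of the cells of $\Gamma$ within distance $rb^{-n}$ of $G_n$ is at most $2\eta\,\E D_{n+m}(x,y)+o(1)$, as $n\to\infty$.
\end{lemma}

\begin{proof}
The assumption of Lemma \ref{lem-force} holds with $H=H'=L^*D_*$ and $c=2$. For each fixed $j$, we have $D_{m-j}\to H$ along $\mathcal M$. So for $1\leq j\leq J$ and large $m\in\mathcal M$, we may apply Proposition \ref{prop-shadow} and Lemma \ref{lem-force} with $(n+j,m-j)$ in place of $(n,m)$, and with $m'=m-j$. The chain $\Gamma$ is the same for all $j$, and the constants do not depend on $j$ or $J$.

Let $X_j$ be the weight of $\Gamma$ within distance $b^{-n-j}$ of $G_n$. If $w,w'$ are intersecting $(n+j)$-cells which are not bad, the part of $\Gamma$ between its first and last visits to their union has weight at most $C(g(w)+g(w'))$, by optimality. Assertion 2 of Proposition \ref{prop-shadow} therefore gives
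\[
X_j\leq R+C\sum_wg(w),
\]
where the sum is over the cells of $\Pi$ within distance $2b^{-n-j}$ of $G_n$.

Let $Y_j$ be the weight of the cells of $\Gamma$ whose distance from $G_n$ lies in $[\xi b^{-n-j},3b^{-n-j}]$. On $\mathcal J_w$, an $(n+j)$-cell $w$ within distance $2b^{-n-j}$ of $G_n$ contributes at least $\xi g(w)/2$ to $Y_j$. By \eqref{force},
\[
\E X_J\leq\E X_j\leq\eta\,\E D_{n+m}(x,y)+C\,\E Y_j+o(1).
\]
The ranges of distances defining the $Y_j$ have bounded overlap, so $\sum_jY_j\leq CD_{n+m}(x,y)$. Average over $j\leq J$, with $J$ large, and take $r=b^{-J}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1.1}]
For a function $Y\geq0$ on $K\times K$ depending on the weights, define
\[
T^nY(x,y)=\inf\sum_jg(w(j))\,Y^{w(j)}\big(F_{w(j)}^{-1}x_{j-1},F_{w(j)}^{-1}x_j\big).
\]
The infimum is over finite sequences from $x$ to $y$ with $w(j)\in\Sigma^n$ and $x_{j-1},x_j\in K_{w(j)}$. Then $T^n$ is the $n$-th iterate of the monotone map $T=T^1$, and $T^nD_m=D_{n+m}$.

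Fix $\eta>0$. We claim that for all large $m\in\mathcal M$, and for $Y=D_*$ or $Y=D_{m'}/L(m')$ with $m'>m$,
\begin{equation}\label{last}
\E T^nY(x,y)\leq(1+C\eta)\frac{\E D_{n+m}(x,y)}{L(m)}+o(1),\qquad n\to\infty,
\end{equation}
where $x\neq y$ and $C$ is independent of $\eta$ and $m$.

Put $\overline Y=\E[Y\mid\F_m]$. By \eqref{jensen}, $\overline Y\leq CD_m$. Also, $\E\sup|\overline Y-D_m/L(m)|\to0$ as $m\to\infty$, uniformly in $Y$. Take $r$ from Lemma \ref{lem-layer}. Let $\mathcal B$ be the event that this supremum exceeds $\eta\zeta$, or that $D_m(z,z')<\zeta L(m)$ for some $z,z'$ with $|z-z'|\geq r$. If $\zeta$ is small and $m$ is large, then $\P(\mathcal B)\leq q_0$, where $q_0$ is given by Proposition \ref{prop-shadow}.

Cut $\Gamma$ into maximal sub-chains lying in single $n$-cells, and use the junction points in the definition of $T^nY$. Condition on $\F_{n+m}$. A sub-chain of weight $\ell$ always contributes at most $C\ell$. If its $n$-cell is not bad and it reaches distance $rb^{-n}$ from $G_n$, it contributes at most $(1+\eta)\ell/L(m)$. By Proposition \ref{prop-shadow} and Lemma \ref{lem-layer}, the remaining sub-chains have expected total weight at most $3\eta\,\E D_{n+m}(x,y)+o(1)$. This proves \eqref{last}.

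Take $Y=D_{m'}/L(m')$ in \eqref{last}, and take the upper limit as $n\to\infty$. Since $\E D_*(x,y)>0$, we get $L(m)\leq(1+C\eta)L(m')$ for all $m'>m$. Hence $L(n)\to L^*$, and $D_n$ converges to the geodesic metric $D=L^*D_*$. As $D$ is continuous and $K$ is compact, $D$ induces the Euclidean topology.

Passing to the limit in $D_{m+1}=TD_m$ along any fixed sequence of points gives $D\leq TD$. Hence $TD\leq T^nD$ for all $n\geq1$. Now take $Y=D_*$ in \eqref{last}, and let $n\to\infty$, $m\to\infty$ and $\eta\to0$ in this order. We obtain $\E TD(x,y)\leq\E D(x,y)$. Both $D$ and $TD$ are continuous, so $D=TD$ almost surely. This is \eqref{glue}.

Finally, return to the original weights, and let $g_n=\max_{\Sigma^n}g$. Then $g_n\to0$ almost surely, by (W2). We have $D_{n,t}\leq g_n^{t-s}D_{n,s}$ for $t>s$, and the reverse inequality for $t<s$. So for $x\neq y$, $D_{n,t}(x,y)$ tends to $0$ in probability if $t>s$, and to $\infty$ if $t<s$. This proves the uniqueness of $s$.
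\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.2}]
The function $t\mapsto\sum_i\E W_i^t$ equals $1$ and has negative derivative at $t=1$. So the weights $W_w/\rho$ satisfy (W1)--(W3). Let $s$ and $D$ be given by Theorem \ref{th1.1} for these weights, let $g$ be their weight function, and put $\beta=1/s$. Since $D$ is geodesic, any $x,y$ can be joined by $k$ steps of length $D(x,y)/k$. This is the chain condition.

The cascade measure is non-degenerate under our assumptions \cite{KP,Bi}. It gives no mass to the boundaries of cells, because its expectation is a self-similar measure with positive weights. Thus $\rho^{-|w|}\mu(K_w)=g(w)\mu^w(K)$, where $0<\mu^w(K)<\infty$ almost surely. On the other hand, iterating \eqref{glue} gives
\[
\max_{z\in K}D^w(z,\partial K)\leq g(w)^{-s}\diam_D(K_w)\leq\diam_{D^w}(K).
\]
The two outer quantities, like $\mu^w(K)$, are positive and finite, and their laws do not depend on $w$. The corollary follows.
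\end{proof}

\end{document}
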